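# Hyperbolic 3-manifolds with arbitrary convex boundary are determined by the boundary metric

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a finite-volume hyperbolic 3-manifold with compact convex boundary is determined by its topology and the path metric of its boundary. No regularity of the boundary is assumed. For non-abelian fundamental group we also prove that every Alexandrov metric of curvature ≥ −1 on the boundary is realized, and that the realization depends continuously on the metric. This extends the theorems of Alexandrov and Pogorelov from convex bodies to manifolds of arbitrary topology.

## 1. Introduction

A *convex hyperbolic manifold* is a quotient $M=C/\Gamma$, where $\Gamma$ is a torsion-free discrete group of isometries of $\mathbb H^3$ and $C$ is an invariant closed convex set with non-empty interior. We say that $M$ has *finite type* if it has finite volume and $\partial M$ is compact and non-empty. Such a manifold is compact apart from finitely many torus cusps.

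Fillastre and Izmestiev [FI] proved that a cusp $T^2\times[0,\infty)$ with convex polyhedral boundary is determined by its boundary metric, and that every convex hyperbolic cone-metric occurs. Their Problem 2 asks for the same statement for general compact manifolds, and they also raise the question for geometrically finite ones. Behind it lies the general Alexandrov–Weyl problem, in which the boundary is an arbitrary convex surface. The best previous results are the following.

- **Small limit sets.** For the ball, existence is due to Alexandrov [A] and uniqueness to Pogorelov [Po]. Existence for the cusp is proved in [FIV]. Luo, Luo and Rao [LLR] extended Pogorelov's theorem to convex sets whose ideal boundary has zero length.
- **Smooth strictly convex boundary.** For compact $M$, existence is due to Labourie [L] and uniqueness to Schlenker [S2].
- **Cone-metrics.** For compact $M$, Prosanov [P2] proved existence. He proved uniqueness for "controllably polyhedral" realizations, which cover an open dense set of cone-metrics.
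- **Convex cores.** Dular and Schlenker [DS] recently proved Thurston's conjecture that a convex cocompact manifold is determined by the metric on the boundary of its convex core. This is the case of boundary metrics of constant curvature $-1$.
- **Arbitrary convex boundary.** Slutskiy [Sl] proved existence for quasi-Fuchsian manifolds. Prosanov [P1] proved uniqueness among Fuchsian manifolds.

We solve the problem for all manifolds of finite type.

**Theorem A.** *Let $F:M_0\to M_1$ be a homeomorphism between convex hyperbolic manifolds of finite type. If $F$ restricts to an isometry of the path metrics of the boundaries, then $F$ is homotopic, relative to the boundary, to an isometry.*

To include existence, fix an oriented $M$ of finite type with non-abelian fundamental group $G$. Put $\Sigma=\partial M$, and let $\widetilde\Sigma$ be the boundary of the universal cover of $M$. An *Alexandrov metric* on $\Sigma$ is a length metric on each component that induces the topology and has curvature $\ge-1$ in Alexandrov's sense.

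A *realization* of such a metric $d$ is a triple $(\rho,C,x)$ where

- $\rho:G\to \mathrm{PSL}_2\mathbb C$ is discrete and faithful;
- $C\subset\mathbb H^3$ is an invariant closed convex set and $C/\rho(G)$ has finite volume;
- $x:(\widetilde\Sigma,d)\to\partial C$ is an equivariant orientation-preserving isometry of path metrics.

As in Alexandrov's theorem, $C$ may be two-dimensional. Then $\partial C$ means its two sides, glued along the relative boundary. This can happen only when $M$ is an interval bundle over a compact surface.

**Theorem B.** *Every Alexandrov metric on $\Sigma$ has a realization. It is unique up to $\mathrm{PSL}_2\mathbb C$, and it depends continuously on the metric for uniform convergence of distances.*

Prosanov [P2] showed that convex realizations of cone-metrics are *bent*: away from finitely many vertices, each boundary point lies inside a geodesic segment of $M$. They need not be locally polyhedral. With this necessary reading of "polyhedral", Theorem B settles Problem 2 of [FI] for all convex cone-metrics. It also contains the uniqueness statement in Thurston's conjecture. We do not treat non-compact boundaries, that is, rank-one cusps.

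**Method and credit.** The main new step is Theorem 6.1. Within a conformal class, the smooth realization of $e^{2\varphi}h$ depends Hölder continuously on $\varphi\in L^1$. The constants require no upper curvature bound, no uniform strict convexity and no lower bound on the volume.

We start from an integration by parts (Section 3). It is a version, for conformal variations, of the one in [DS, Lemma 1.5], and uses the gauge of [S1]. It says that the Hilbert–Einstein functional $\int H\,dA-2\,\mathrm{Vol}$, whose discrete form drives [FI], is convex in $e^{\varphi}$. The idea of integrating such an inequality along a path also appears in [DS], for boundaries of constant curvature.

We integrate along a special path in a conformal class and control all the terms by potential theory. Reshetnyak's theory of singular conformal metrics then gives the theorems. No uniform estimate transverse to the conformal classes is needed.

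## 2. Background

Until Section 8, $M$ is as in Theorem B and $\Sigma$ carries an arbitrary smooth structure. All its components have genus at least 2. Points in different components are at infinite distance, and estimates on distances are meant componentwise. We write $\Delta=\operatorname{div}\operatorname{grad}$, and $\mathbb B_R$ for the closed ball of radius $R$ about the origin of $\mathbb H^3$.

### Kleinian groups

For any realization, $\Gamma=\rho(G)$ is geometrically finite. The outward normal rays of $C$ end in an open subset of the domain of discontinuity $\Omega$ with compact quotient. Finite volume forces this subset to be all of $\Omega$. Hence there are no rank-one cusps, and the ideal boundary of $C$ is the limit set.

Fix two non-commuting elements of $G$ that lie in no $\mathbb Z^2$ subgroup. Their images are loxodromic. We always *normalize* $\rho$ so that the repelling and attracting fixed points of the first are $0,\infty$ and the attracting fixed point of the second is $1$.

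We use the following standard consequences of Ahlfors–Bers theory and Marden's isomorphism theorem; see [M, §§8–10] and [K, Ch. 8].

**(K1)** For each conformal structure $c$ on $\Sigma$ there is a unique normalized, faithful, geometrically finite $\rho_c$ with an equivariant holomorphic diffeomorphism $(\widetilde\Sigma,c)\to\Omega(\rho_c)$. This diffeomorphism is unique and depends continuously on $c$. The representation depends only on the class of $c$ in the Teichmüller space $\mathcal T$, which has dimension $-3\chi(\Sigma)$. The map $c\mapsto\rho_c$ is a smooth immersion of $\mathcal T$.

**(K2)** If $c$ ranges over a compact subset of $\mathcal T$, the $\rho_c$ are conjugate by a compact family of quasiconformal maps. Hence, for each $R$, only finitely many $\gamma\in G$ satisfy $\rho_c(\gamma)\mathbb B_R\cap\mathbb B_R\ne\emptyset$ for some such $c$.

**(K3)** The stabilizer in $G$ of each component of $\widetilde\Sigma$ is non-abelian.

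A realization is determined by $\rho$ and by $x$ as a map to $\mathbb H^3$. Indeed, $C$ is the closed convex hull of the image, and in the two-dimensional case the orientation distinguishes the sides.

Fix a finite generating set $G_0$ and a right-invariant Riemannian distance on $\mathrm{PSL}_2\mathbb C$. Fix a fundamental domain $\mathcal F\subset\widetilde\Sigma$ made of finitely many closed triangles. Put
$$\operatorname{dist}\big((\rho,x),(\rho',x')\big)=\sum_{\gamma\in G_0}\operatorname{dist}(\rho(\gamma),\rho'(\gamma))+\max_{\mathcal F}d_{\mathbb H^3}(x,x').$$
Convergence for this distance means $\rho_n\to\rho$ and $x_n\to x$ locally uniformly. This is the topology in Theorem B.

### Convex surfaces

A realization is *smooth* if $x$ is a smooth embedding and the shape operator $B=D\nu$ is positive definite. Here $\nu$ is the outer unit normal and $D$ is the Levi-Civita connection. Write $g$ for the induced metric, $K$ for its curvature and $H=\operatorname{tr}B$. Then $\det B=K+1$. The hyperbolic Gauss map $\widetilde\Sigma\to\Omega$ is conformal for
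$$g^*=g((1+B)\,\cdot\,,(1+B)\,\cdot\,),$$
so $\rho=\rho_{[g^*]}$.

Let $C$ be any closed convex set of dimension at least 2, and let $r_C:\mathbb H^3\setminus C\to\partial C$ be the nearest-point projection. If $e_C$ denotes the path distance in $\mathbb H^3\setminus C$, then
$$d_{\partial C}(r_Cz,r_Cz')\le e_C(z,z')\le d_{\partial C}(r_Cz,r_Cz')+d(z,C)+d(z',C).\tag{2.1}$$
The first inequality holds because $r_C$ does not increase lengths. For the second, push a path slightly off $C$. If $C$ has interior, use a dilation in the Klein model. Otherwise a shortest path consists of at most two segments, and can be pushed off directly.

An outer normal vector of $C$ determines a point of $\partial C$, including its side when $C$ is two-dimensional.

**Lemma 2.1.** *Let smooth convex sets $C_n$ converge to $C$ in the local Hausdorff sense. Suppose that $y_n,y_n'\in\partial C_n$ converge together with their outer normals, and let $y,y'\in\partial C$ be determined by the limit normals. Then $\limsup d_{\partial C_n}(y_n,y_n')\le d_{\partial C}(y,y')$.*

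*Proof.* Move a distance $t$ along the normals to get $z_n\to z$ and $z_n'\to z'$. A compact subset of $\mathbb H^3\setminus C$ misses $C_n$ for large $n$. By (2.1), the limsup is at most $e_C(z,z')\le d_{\partial C}(y,y')+2t$. Let $t\to0$. ∎

## 3. The energy inequality

Let $\theta$ be the identity, viewed as a vector-valued 1-form. For a vector field $V$ and a vector-valued 1-form $a$, put
$$(\theta\times V)(e)=e\times V,$$
$$(\theta\times a)(e,e')=e\times ae'-e'\times ae=(\operatorname{tr}a-a^{T})(e\times e').$$
We also write $D$ for the covariant exterior derivative. Then $D(\theta\times V)=-\theta\times DV$. Since the curvature is $-1$,
$$D^2V=\theta\times(\theta\times V),\qquad D^2V(e,e')=(e\times e')\times V.$$

For a vector field $X$, put $W=\frac12\operatorname{curl}X$ and
$$\alpha=DX+\theta\times W,\qquad\beta=DW-\theta\times X.$$
Thus $\alpha$ is the symmetric part of $DX$, and
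$$D\alpha=-\theta\times\beta,\qquad D\beta=\theta\times\alpha.\tag{3.1}$$
Both $\alpha$ and $\beta$ vanish for Killing fields.

Let $\sigma(y)\in\mathfrak{sl}_2\mathbb C$ be the Killing field whose value and half-curl at $y$ are $X(y)$ and $W(y)$. Expanding $(X,W)$ in a basis of Killing fields shows that $d\sigma(e)$ has value $\alpha e$ and half-curl $\beta e$ at $y$. So on $\mathbb B_R$,
$$|d\sigma|\le \mathrm{const}(R)\,(|\alpha|+|\beta|).\tag{3.2}$$

Now consider a smooth family of smooth realizations $(\rho_t,C_t,x_t)$. Dots denote derivatives at $t=0$. We drop the index $0$, identify $\widetilde\Sigma$ with $\partial C$, and put
$$Y=\dot x,\qquad z(\gamma)=\dot\rho(\gamma)\rho(\gamma)^{-1}.$$
Then $Y-\gamma_*Y=z(\gamma)$ for all $\gamma\in G$.

**Proposition 3.1.** *Suppose $\dot g=2ug$. There are a smooth vector field $X$ on $C$ and a function $f$ on $\Sigma$ such that $X-\gamma_*X=z(\gamma)$, $X=Y+f\nu$ on $\partial C$, and*
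$$\int_{C/\Gamma}(|\alpha|^2+|\beta|^2)\,dV+\int_\Sigma Hf^2\,dA\ \le\ E:=\int_\Sigma u(\dot H+uH)\,dA.\tag{3.3}$$

*Proof.* **Gauge.** By a partition of unity, extend $Y$ to $C$ so that $Y-\gamma_*Y=z(\gamma)$ and $\operatorname{div}Y=0$ along $\partial C$. In each cusp, use upper half-space coordinates in which the deformed lattice has constant area. There we take $Y$ to be a Killing field plus a horizontal linear field of trace zero. The symmetric part of $DY$ is then trace-free, divergence-free, and bounded with all its derivatives.

Consider $\mathcal L=\nabla^*\nabla+2$, which equals the Hodge Laplacian plus 4. For any vector field $X$,
$$2\operatorname{div}\alpha=-\mathcal LX+\operatorname{grad}\operatorname{div}X.\tag{3.4}$$
So $\mathcal LY$ is invariant and has compact support in $C/\Gamma$.

Solve $\mathcal Lv=-\mathcal LY$ on $C/\Gamma$, with $v$ normal to the boundary and $\operatorname{div}v=0$ there. These are the relative boundary conditions of Hodge theory. Lax–Milgram and elliptic regularity give a smooth solution. Interior estimates on unit balls of $\mathbb H^3$, integrated over the cusps, show that all its derivatives are in $L^2$.

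Put $X=Y+v$, and write $v=f\nu$ on the boundary. The invariant function $\operatorname{div}X$ is annihilated by $4-\Delta$ and vanishes on the boundary, so it is zero. By (3.4), $\alpha$ is trace-free and divergence-free.

**Interior term.** The curl $*D\alpha$ of a symmetric, trace-free, divergence-free tensor is symmetric and trace-free. By (3.1), the same holds for $\beta$, and $*D\alpha=\beta$, $*D\beta=-\alpha$. Stokes' theorem, valid because $\alpha,\beta\in L^2$, gives
$$\int_{C/\Gamma}(|\alpha|^2+|\beta|^2)\,dV=\int_\Sigma\langle\alpha\wedge\beta\rangle.\tag{3.5}$$

**Boundary term.** From now on, forms are restricted to $T\Sigma$. Since $\dot g=2ug$, there is a unique field $W_0$ along the boundary with $D_eY=ue+W_0\times e$ for tangent $e$. Put $\beta_0=DW_0-\theta\times Y$ and $w=W-W_0$. Then $w$ is invariant, and
$$\alpha=u\theta+Dv+\theta\times w,\qquad\beta=\beta_0+Dw-\theta\times v.\tag{3.6}$$
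As $Dv=df\,\nu+fB$, the symmetry of $\alpha$ shows that $w$ is tangent to $\Sigma$.

The variation of $\nu$ is $W_0\times\nu$. Differentiating $D_e\nu=dx(Be)$ in $t$ gives
$$D_eW_0\times\nu+W_0\times Be+(Y\times e)\times\nu=\dot Be+uBe+W_0\times Be.$$
That is, $\dot B+uB=\beta_0\times\nu$. Taking traces gives $\langle\theta\wedge\beta_0\rangle=-(\dot H+uH)\,dA$.

Also $\langle\theta\wedge(\theta\times v)\rangle=2f\,dA$, and $\langle\theta\wedge\beta\rangle=0$ because $\beta$ is symmetric. So (3.6) gives
$$\langle\theta\wedge Dw\rangle=(\dot H+uH+2f)\,dA.\tag{3.7}$$

Insert the three terms of $\alpha$ from (3.6) in (3.5). The first contributes zero. The second contributes
$$\int\langle Dv\wedge\beta\rangle=-\int\langle v,\theta\times\alpha\rangle=-\int f(2u+fH)\,dA.$$

For the third, $\langle(\theta\times w)\wedge\beta\rangle=-\langle w,\theta\times\beta\rangle=\langle w,D\alpha\rangle$. On $\Sigma$ we have $D^2v=(\nu\times v)\,dA=0$, so $D\alpha=D(u\theta)-\theta\times Dw$. Since $w$ is tangent and $\langle D_ew,\nu\rangle=-\langle Bw,e\rangle$, we have $\langle w,\theta\times Dw\rangle=\langle Bw,w\rangle\,dA$. After an integration by parts, the third term contributes
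$$\int u\langle\theta\wedge Dw\rangle-\int\langle Bw,w\rangle\,dA.$$

Add the contributions and use (3.7). The terms in $uf$ cancel, leaving
$$\int_{C/\Gamma}(|\alpha|^2+|\beta|^2)\,dV+\int_\Sigma\big(Hf^2+\langle Bw,w\rangle\big)\,dA=E.\qquad∎$$

The function $\sigma$ attached to this $X$ satisfies
$$\sigma(\gamma y)=\mathrm{Ad}_{\rho(\gamma)}\sigma(y)+z(\gamma).\tag{3.8}$$

For $\xi\in\mathfrak{sl}_2\mathbb C$ put $\partial\xi(\gamma)=\xi-\mathrm{Ad}_{\rho(\gamma)}\xi$. If $z=\partial\xi$, the normalization forces $\xi$ to vanish at $0,1,\infty$, so $\xi=0$ and $z=0$. Measuring cocycles on $G_0$, linear algebra therefore gives
$$|z|+|\xi|\le\mathrm{const}\cdot|z-\partial\xi|,\tag{3.9}$$
uniformly on compact subsets of $\mathcal T$.

**Corollary 3.2.** *If $\dot g=0$, then $\dot\rho=0$ and $\dot x=0$.*

*Proof.* By (3.3) and (3.2), $f=0$ and $\sigma$ is a constant $\xi$. By (3.8) and (3.9), $z=0$ and $\xi=0$. So $X=0$, and $\dot x=0$. ∎

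## 4. Uniform estimates

Fix a $C^\infty$-compact set $\mathcal H$ of hyperbolic metrics on $\Sigma$, an exponent $\lambda>2$ and a number $\Lambda$. Call a smooth metric $g=e^{2\varphi}h$ *controlled* if
$$h\in\mathcal H,\qquad K_g>-1,\qquad\|e^\varphi\|_{L^\lambda(h)}\le\Lambda.$$
The constants implicit in $\lesssim$ depend only on $M,\mathcal H,\lambda,\Lambda$ and the choices made in Section 2. Laplacians and $L^q$ norms on $\Sigma$ refer to $h$. The curvature condition reads
$$\Delta\varphi<e^{2\varphi}-1.\tag{4.1}$$
Put $\varepsilon=1-2/\lambda$.

**Lemma 4.1.** *Let $(\rho,C,x)$ be a smooth realization of a controlled metric.*

1. *$\varphi\ge0$, $\|\Delta\varphi\|_1\lesssim1$, and $d_h\le d_g\lesssim d_h^{\,\varepsilon}$.*
2. *The measure $\mu=H\,dA_g$ gives mass $\lesssim r^\varepsilon$ to every $h$-disc of radius $r$.*
3. *$[g^*]$ lies in a fixed compact subset of $\mathcal T$, and $x(\mathcal F)\subset\mathbb B_{R-1}$ for a fixed $R$.*
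4. *If $K+1\ge\delta$, then $\operatorname{Vol}(C\cap\mathbb B_R)\gtrsim\sqrt\delta$.*

*Proof.* (1) Apply (4.1) at a minimum of $\varphi$ to get $\varphi\geq0$. Since $\Delta\varphi$ has integral zero, (4.1) also bounds its $L^1$ norm. A $g$-distance function has $h$-gradient at most $e^\varphi$, so Morrey's inequality gives the Hölder bound.

(2) Consider the part of $\partial C$ in a ball of $\mathbb H^3$ of radius $r$. Its outward normal segments of length $r$ are disjoint and lie in the concentric ball of radius $2r$. The Jacobian of the normal exponential map is $\det(\cosh s+B\sinh s)\ge Hs$. So the integral of $H$ over this part is at most $2r^{-2}\operatorname{Vol}\mathbb B_{2r}$. Hence $g$-balls of bounded radius $r$ have $\mu$-mass $\lesssim r$. Now use (1).

(3) We have $g^*\ge g\ge h$ and $\operatorname{Area}(g^*)=\int(2+K+H)\,dA_g\lesssim1$. For each essential simple closed curve $\ell$, the extremal lengths therefore satisfy
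$$\operatorname{Ext}_{g^*}(\ell)\gtrsim\operatorname{length}_h(\ell)^2\gtrsim\operatorname{Ext}_h(\ell),$$
where $\operatorname{length}_h$ is the length of the geodesic representative. The second inequality uses the compactness of $\mathcal H$. Kerckhoff's formula [Ke], $d_{\mathcal T}=\frac12\log\sup_\ell \operatorname{Ext}_h(\ell)/\operatorname{Ext}_{g^*}(\ell)$, gives the first claim.

Choose two non-commuting elements in the stabilizer of each component meeting $\mathcal F$, using (K3). By (1), they move the corresponding points of $x(\mathcal F)$ a bounded distance. If such points escaped to infinity along a sequence of realizations, the two elements would share a fixed point at infinity under a limit $\rho_c$. This is impossible in a torsion-free Kleinian group.

(4) In the Klein model, $Q=C\cap\mathbb B_R$ is a Euclidean convex body. On $\mathbb B_R$ the Euclidean and hyperbolic metrics are comparable, and so are the second fundamental forms. Thus $x(\mathcal F)\subset\partial Q$ has area $\gtrsim1$ and Euclidean Gauss curvature $k\gtrsim\delta$. The affine isoperimetric inequality gives
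$$\delta^{1/4}\lesssim\int_{x(\mathcal F)}k^{1/4}\,dA\lesssim\operatorname{Vol}(Q)^{1/2}.$$
To see this directly, recall that the integral is invariant under volume-preserving affine maps. By John's theorem we may assume $\operatorname{diam}Q\lesssim\operatorname{Vol}(Q)^{1/3}$. Then apply Hölder's inequality and $\int k\,dA\le4\pi$. ∎

**Lemma 4.2.** *In Proposition 3.1, suppose that $g$ is controlled and $K+1\ge\delta$, with $0<\delta\le1$. Then*
$$|z|^2+\int_{\mathcal F}|\dot x|^2\,dA_h\lesssim\delta^{-1/2}E.$$

*Proof.* Choose a uniform $R'\geq R$ with $\rho(\gamma)\mathbb B_R\subset\mathbb B_{R'}$ for $\gamma\in G_0$. Put $Q=C\cap\mathbb B_R$ and $Q'=C\cap\mathbb B_{R'}$, and work in the Klein model.

By (K2), $Q'\to C/\Gamma$ has bounded multiplicity. The Poincaré constant of a convex domain is bounded in terms of its diameter alone [Be]. So, with $\xi$ the mean of $\sigma$ on $Q'$, (3.2) and (3.3) give
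$$\int_{Q'}\big(|\sigma-\xi|^2+|d\sigma|^2\big)\lesssim E.$$

By (3.8),
$$(z-\partial\xi)(\gamma)=(\sigma(\gamma y)-\xi)-\mathrm{Ad}_{\rho(\gamma)}(\sigma(y)-\xi).$$
Square and integrate over $y\in Q$. Lemma 4.1(4) and (3.9) give $|z|^2+|\xi|^2\lesssim\delta^{-1/2}E$.

The inradius $r$ of $Q$ is at least $\operatorname{Vol}Q/\operatorname{Area}\partial Q\gtrsim\sqrt\delta$. If $y_0$ is the centre of an inscribed ball, then
$$r\int_{\partial Q}|\sigma-\xi|^2\le\int_Q\operatorname{div}\big(|\sigma-\xi|^2(y-y_0)\big)\lesssim E.$$
Hence $\int_{\mathcal F}|X|^2\,dA_g\lesssim\delta^{-1/2}E$.

Finally, $H\ge2\sqrt\delta$, so (3.3) bounds $\int f^2\,dA_g$ by $\delta^{-1/2}E$. Since $\dot x=X-f\nu$ and $dA_h\le dA_g$, the lemma follows. ∎

**Lemma 4.3.** *Let $(\rho_n,C_n,x_n)$ be smooth realizations of controlled metrics whose distances converge uniformly to $d$. Then a subsequence converges to a realization of $d$.*

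*Proof.* By Lemma 4.1 we may assume that $\rho_n\to\rho=\rho_c$, that $x_n\to x$ locally uniformly, and that $C_n\to C$. The set $C$ is invariant, so it has dimension at least 2. Limits of the normals $\nu_n$ are outer normals of $C$.

Suppose that $C$ is two-dimensional, and consider the preimage under $x$ of its relative interior. On each compact connected subset of this open set, $\nu_n$ is eventually close to one of the two normals of the plane. After taking a diagonal subsequence, $\nu_n$ converges locally uniformly there, and the limit selects a side. So in all cases $x$ is a continuous equivariant map to $\partial C$.

This map does not increase lengths. By Lemma 2.1 it does not decrease distances. So it is an isometric embedding.

To see that it is onto, let $y=r_C(y')$ with $y'\notin C$, and write $r_{C_n}(y')=x_n(p_n)$. By (K2), the $p_n$ lie in finitely many translates of $\mathcal F$. Any limit point $p$ has $x(p)=y$. Orientation is preserved because local degree is stable under uniform convergence.

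Finally, $\partial C/\rho(G)$ is compact and has as many components as $\Omega(\rho_c)/\rho(G)$. Each component cuts off a different infinite-volume end. So all such ends are cut off, and $C/\rho(G)$ has finite volume. ∎

## 5. Smooth realizations

For compact $M$ the next result is due to Labourie and Schlenker [L, S2]. We give a proof, by the same continuity method, that allows cusps.

**Proposition 5.1.** *Every smooth metric $g$ with $K>-1$ has exactly one normalized smooth realization $\mathcal R(g)$. The map $\mathcal R$ is continuous for the $C^\infty$ topology and takes smooth paths to smooth paths.*

*Proof.* Let $\mathcal S$ be the space of normalized smooth realizations and $\mathcal G$ the space of smooth metrics with $K>-1$, both with the smooth topology. Let $I:\mathcal S\to\mathcal G$ assign the induced metric.

*$I$ is a local diffeomorphism.* By (K1), $\mathcal S$ is locally parametrized by $-3\chi(\Sigma)$ real parameters and a vector field along $\Sigma$. A variation $V+j\nu$, with $V$ tangent, changes $g$ by $\mathrm{Lie}_Vg+2j\,\mathrm{II}$, where $\mathrm{II}=g(B\,\cdot\,,\cdot)$. The parameters add a term of finite rank.

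Eliminate $j$ by working modulo the line bundle $\mathbb R\,\mathrm{II}$. The resulting operator on $V$ is elliptic, because a symmetric product of two covectors is never definite. Deforming $\mathrm{II}$ to $g$ turns it into the conformal Killing operator, which has index $3\chi(\Sigma)$.

So $dI$ has index zero, and it is bijective by Corollary 3.2. The inverses form a smooth tame family [H, II.3.3], and the Nash–Moser theorem [H, III.1.1.1] applies.

*$I$ is proper.* Suppose that the induced metrics of a sequence in $\mathcal S$ converge in $\mathcal G$. They are controlled, and $K_n+1$ is bounded below by a positive constant. By Lemmas 4.3 and 4.1(4), a subsequence converges to a realization with non-empty interior.

In the Klein model the boundaries are then locally graphs of uniformly Lipschitz convex functions $U_n$. These satisfy
$$\det\nabla^2U_n=(K_n+1)\,\Phi(y,U_n,\nabla U_n),$$
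with $\Phi$ smooth and positive. In dimension two, a convex function whose Monge–Ampère measure has density between positive constants is strictly convex. So Caffarelli's interior estimates apply uniformly; see [F] for both facts.

They first give $C^{1,a}$ bounds for some $a>0$. Since the $x_n$ are uniformly bi-Lipschitz in these charts, the right side is then Hölder, and we get $C^{2,a}$ bounds. An isometry between $C^{k,a}$ metrics is $C^{k+1,a}$, with estimates. Schauder theory now bounds all derivatives of $U_n$ and $x_n$. So the convergence is smooth.

*$\mathcal S$ is connected and non-empty.* By (K1), any smooth metric $k$ on $\Sigma$ defines an invariant conformal metric on $\Omega(\rho_{[k]})$. For $t$ large, locally uniformly in $k$, the Epstein surface of $e^{2t}k$ is a smooth realization depending continuously on $k$ [KS, §5]. When $k=g^*$, these are the parallel surfaces of the given realization. So two realizations can be joined by pushing both far out and interpolating their metrics $g^*$.

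*$\mathcal G$ is connected and simply connected.* The set of all metrics is convex. Scaling up preserves $\mathcal G$ and eventually moves any compact family of metrics into $\mathcal G$.

Hence $I$ is a covering with one sheet. ∎

## 6. Hölder stability in a conformal class

**Theorem 6.1.** *There is a uniform $\tau>0$ such that, for controlled metrics $e^{2\varphi_0}h$ and $e^{2\varphi_1}h$,*
$$\operatorname{dist}\big(\mathcal R(e^{2\varphi_0}h),\mathcal R(e^{2\varphi_1}h)\big)\lesssim\|\varphi_0-\varphi_1\|_1^{\tau}.$$

*Proof.* Put $\zeta=\varphi_0-\varphi_1$, which we may assume is non-zero, and $\eta=\min(1,\|\zeta\|_1^{\varepsilon/4})$. By Lemma 4.1, $\|\zeta\|_1+\|\Delta\zeta\|_1\lesssim1$.

**Step 1: a potential estimate.** We claim that there is a uniform $a\in(0,1]$ such that
$$\int|\zeta|e^{2a|\zeta|}\,d\mu\lesssim\eta\tag{6.1}$$
for every measure $\mu$ that gives mass $\lesssim r^\varepsilon$ to discs of radius $r$.

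Let $P_t$ be the heat semigroup of $h$. The Gaussian bound for its kernel gives $\|P_t\mu\|_\infty\lesssim t^{\varepsilon/2-1}$ for bounded $t$. From $\zeta=P_t\zeta-\int_0^tP_s\Delta\zeta\,ds$ we get
$$\int|\zeta|\,d\mu\lesssim t^{\varepsilon/2-1}\|\zeta\|_1+t^{\varepsilon/2}.$$
With $t=\|\zeta\|_1$, this is $\lesssim\eta^2$.

Green's formula gives
$$|\zeta(p)|\lesssim1+\int\log^+\frac1{d_h(p,p')}\,|\Delta\zeta(p')|\,dA_h(p').$$
The integrals $\int d_h(p,p')^{-\varepsilon/2}\,d\mu(p)$ are uniformly bounded. So Jensen's inequality gives $\int e^{5a|\zeta|}\,d\mu\lesssim1$ for a small uniform $a$. Cauchy–Schwarz now gives (6.1).

**Step 2: the path.** For $s\in\mathbb R$, define $\omega_s$ by
$$e^{-2\omega_s}=\frac{e^{-2\varphi_0}+e^se^{-2\varphi_1}}{1+e^s}.$$
The curvature of a metric $b^{-1}h$ is $\frac12\Delta b-\frac{|\nabla b|^2}{2b}-b$, which is concave in $b$. So $e^{2\omega_s}h$ has curvature $>-1$.

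Enlarge these metrics slightly by setting
$$\delta(s)=\frac{\eta}{\cosh as},\qquad\Psi_s=\omega_s+\delta(s),\qquad g_s=e^{2\Psi_s}h.$$
Then
$$K_{g_s}+1\ge1-e^{-2\delta(s)}\ge\tfrac12\eta e^{-a|s|}.\tag{6.2}$$
Since $\Psi_s\le\max(\varphi_0,\varphi_1)+1$, the $g_s$ are controlled with $6\Lambda$ in place of $\Lambda$. They converge smoothly to $e^{2\varphi_0}h$ as $s\to-\infty$, and to $e^{2\varphi_1}h$ as $s\to+\infty$.

With $L(s)=\log(1+e^s)$ we have $\omega_s=\varphi_0-\frac12\big(L(s+2\zeta)-L(s)\big)$. Moreover $0<L'<1$ and $|L''|,|L'''|\le e^{-|s|}\le e^{-a|s|}$. Therefore
$$|\dot\Psi_s|+|\ddot\Psi_s|+\dot\Psi_s^2\lesssim e^{-a|s|}\big(|\zeta|e^{2a|\zeta|}+\eta\big).\tag{6.3}$$

**Step 3: the length of the path.** Let $\mu_s=H_s\,dA_{g_s}$ be the mean curvature measure of $\mathcal R(g_s)$. Here $u=\dot\Psi_s$, and the area form has derivative $2u\,dA$. So the energy in (3.3) is
$$E(s)=\frac d{ds}\int\dot\Psi_s\,d\mu_s-\int(\ddot\Psi_s+\dot\Psi_s^2)\,d\mu_s.$$
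By Lemma 4.1(2), estimate (6.1) applies to every $\mu_s$. With (6.3) it gives, for every integer $k$,
$$\int_k^{k+1}E(s)\,ds\lesssim\eta e^{-a|k|}.$$

Let $N(s)=\big(|z|^2+\int_{\mathcal F}|\dot x|^2\,dA_h\big)^{1/2}$ be the speed of $\mathcal R(g_s)$. Lemma 4.2, (6.2) and Cauchy–Schwarz give
$$\int_k^{k+1}N(s)\,ds\lesssim(\eta e^{-a|k|})^{-1/4}(\eta e^{-a|k|})^{1/2}.$$
Summing over $k$, we get $\int_{\mathbb R}N\,ds\lesssim\eta^{1/4}$.

So the two representations at the ends of the path differ on $G_0$ by $\lesssim\eta^{1/4}$. The pointwise distance between the two boundary maps has $L^2(\mathcal F)$ norm $\lesssim\eta^{1/4}$. By Lemma 4.1(1) this function is uniformly Hölder. Its maximum is therefore bounded by a constant times a fixed positive power of its $L^2$ norm. ∎

## 7. Alexandrov metrics

An *approximation* of an Alexandrov metric $d$ is a sequence $(S_n,g_n,q_n)$, where $(S_n,g_n)$ is a smooth closed surface with $K>-1$ and $q_n:S_n\to\Sigma$ is a homotopy equivalence, such that
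$$\sup_{p,p'}|d(q_np,q_np')-d_{g_n}(p,p')|\to0.$$
We use four known results.

**(A1)** Every Alexandrov metric has an approximation. Indeed, it is a Gromov–Hausdorff limit of smooth surfaces with $K\ge-1$ [Ri, Theorem A.1]. Perelman's stability theorem [Ka] provides homeomorphisms $q_n$, and a slight rescaling makes $K>-1$.

**(A2)** On closed surfaces with $K\ge-1$, bounded diameter and area bounded below, there is a uniform isoperimetric inequality: a curve of length $\ell$ separating regions of areas $A,A'$ has $\ell^2\gtrsim\min(A,A')$ [Cr].

**(A3)** (Reshetnyak.) Let $h_n\to h$ smoothly and $\varphi_n\to\varphi$ in $L^1$. Suppose that
$$-\Delta_{h_n}\varphi_n\,dA_{h_n}=\kappa_n-m_n,\tag{7.1}$$
where the positive measures $\kappa_n,m_n$ converge weakly to $\kappa,m$. If $\kappa$ has no atom of mass $\ge2\pi$, then the distances of $e^{2\varphi_n}h_n$ converge uniformly to those of $e^{2\varphi}h$. This is the local theorem [Re, Theorem 7.3.1], applied in isothermal charts for $h_n$ converging to charts for $h$.

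**(A4)** (Huber, Reshetnyak.) An isometry between the length metrics of two such limits $e^{2\varphi}h$ and $e^{2\varphi'}h'$ is a conformal diffeomorphism carrying one metric tensor to the other; see [Re, §7] and [T, Théorème 6.4].

**Lemma 7.1.** *An Alexandrov metric $d$ determines a smooth structure, a hyperbolic metric $h$ and a function $\varphi$ on $\Sigma$ with the following property. Every approximation has a subsequence with diffeomorphisms $\psi_n:\Sigma\to S_n$ such that $q_n\psi_n\to\mathrm{id}$ uniformly and $\psi_n^*g_n=e^{2\varphi_n}h_n$, where the $h_n$ are hyperbolic and*
$$h_n\to h\text{ smoothly},\qquad\varphi_n\to\varphi\text{ in }L^1,\qquad\sup_n\|e^{\varphi_n}\|_\lambda<\infty\text{ for some }\lambda>2.\tag{7.2}$$

*Proof.* Work on one component. The diameters are bounded. The areas are bounded above by Bishop's inequality and below by Gauss–Bonnet.

For large $n$, a sufficiently short loop in $S_n$ is mapped by $q_n$ into a disc, so it is contractible. Hence the systoles are bounded below, and so are the extremal lengths of all essential curves. By the collar lemma, the systoles of the conformal hyperbolic metrics are bounded below.

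Mumford's compactness theorem gives a hyperbolic surface $(S,h)$ and, along a subsequence, diffeomorphisms $\psi_n:S\to S_n$ with $\psi_n^*g_n=e^{2\varphi_n}h_n$ and $h_n\to h$ smoothly.

We have $\varphi_n\ge0$, and (7.1) holds with
$$\kappa_n=(K_n+1)\,dA_{g_n},\qquad m_n=(e^{2\varphi_n}-1)\,dA_{h_n}.$$
These are positive measures of bounded mass. Along a subsequence they converge weakly to $\kappa,m$, and $\varphi_n\to\varphi$ in $L^1$ and almost everywhere. By Fatou's lemma, $e^{2\varphi}\in L^1$.

We check that the atoms of $\kappa$ have mass less than $2\pi$. Let $A(r)$ and $\ell(r)$ be the $g_n$-area and $g_n$-perimeter of an $h_n$-disc of small radius $r$. Its complement has area bounded below, because $\varphi_n\ge0$. By (A2) and Cauchy–Schwarz,
$$A(r)\lesssim\ell(r)^2\le2\pi\sinh r\cdot A'(r).$$
Hence $A(r)\lesssim r^b$ for a uniform $b>0$, and so $m$ has bounded logarithmic potential. An atom of $\kappa$ at $p$ of mass $\ge2\pi$ would then give $\varphi\ge-\log d_h(p,\cdot)-\mathrm{const}$. This contradicts $e^{2\varphi}\in L^1$.

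Thus each point is the centre of a small disc $U$ with $\kappa_n(U)\le2\pi\vartheta$ for some $0<\vartheta<1$ and all large $n$. On a smaller disc, Green's formula gives
$$\varphi_n(p)\le\mathrm{const}+\frac1{2\pi}\int_U\log\frac1{d_h(p,p')}\,d\kappa_n(p').$$
By Jensen's inequality, as in Brezis–Merle [BM], $e^{\varphi_n}$ is bounded there in $L^\lambda$ for $2<\lambda<2/\vartheta$. A finite cover gives (7.2).

By (A3), the distances of $\psi_n^*g_n$ converge to those of $e^{2\varphi}h$. The maps $q_n\psi_n$ are onto and their distortion tends to zero. So a subsequence converges uniformly to an isometry $(S,e^{2\varphi}h)\to(\Sigma,d)$. Use it to identify $S$ with $\Sigma$. By (A4), the resulting smooth structure, $h$ and $\varphi$ do not depend on the approximation. ∎

**Lemma 7.2.** *If metrics $e^{2\varphi_n}h_n$ with $K>-1$ satisfy (7.2), then the pairs $\mathcal R(e^{2\varphi_n}h_n)$ converge, and the limit depends only on $(h,\varphi)$.*

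*Proof.* Passing to the limit, $\varphi\ge0$, $e^\varphi\in L^\lambda$, and $\Delta\varphi\le e^{2\varphi}-1$ as distributions. We smooth $\varphi$ while keeping this inequality. For $0<t\le1$ put
$$e_t=P_t(e^{2\varphi})-e^{2P_t\varphi},\qquad b_t=(1-\Delta)^{-1}(e_t+t),\qquad\varphi^t=P_t\varphi+b_t.$$
By Jensen's inequality $e_t\ge0$, and by dominated convergence $e_t\to0$ in $L^{\lambda/2}$ as $t\to0$. Hence $b_t>0$, and $b_t\to0$ uniformly because $\lambda/2>1$.

So $\varphi^t\to\varphi$ in $L^1$, and $e^{\varphi^t}$ is bounded in $L^\lambda$. Since $P_t\varphi\ge0$,
$$\Delta\varphi^t\le e^{2P_t\varphi}+b_t-1-t<e^{2\varphi^t}-1.$$
Thus $e^{2\varphi^t}h$ has curvature $>-1$. For fixed $t$, so does $e^{2\varphi^t}h_n$ when $n$ is large.

Apply Theorem 6.1 to $\varphi_n$ and $\varphi^t$ in the conformal class of $h_n$, with $\mathcal H=\{h_n\}\cup\{h\}$. By Proposition 5.1, $\mathcal R(e^{2\varphi^t}h_n)\to\mathcal R(e^{2\varphi^t}h)$. Therefore
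$$\limsup_{n\to\infty}\operatorname{dist}\big(\mathcal R(e^{2\varphi_n}h_n),\mathcal R(e^{2\varphi^t}h)\big)\lesssim\|\varphi-\varphi^t\|_1^\tau,$$
with a constant independent of $t$. So the sequence is Cauchy in the complete space of equivariant pairs $(\rho,x)$. Its limit is $\lim_{t\to0}\mathcal R(e^{2\varphi^t}h)$. ∎

For an Alexandrov metric $d$, write $\mathcal R(d)$ for the limit attached to the pair $(h,\varphi)$ of Lemma 7.1.

## 8. Proofs of the theorems

### Proof of Theorem B

**Existence.** Take an approximation of $d$ by (A1), and apply Lemma 7.1. The metrics $\psi_n^*g_n$ are controlled, and their distances converge uniformly to $d$. By Lemmas 7.2 and 4.3, $\mathcal R(d)$ is a realization of $d$.

**Uniqueness.** Let $(\rho,C,x)$ be any normalized realization of $d$, and put $\Gamma=\rho(G)$. The function $\cosh d(\cdot,C)$ is invariant, and its Hessian has a locally uniform positive lower bound outside $C$. Apply Greene–Wu smoothing [GW] on a compact shell in the quotient, and take a level set. This gives invariant convex sets $C_n$ with smooth boundary and $B>0$, which contain $C$ in their interior and lie within $1/n$ of $C$.

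Let $S_n=\partial C_n/\Gamma$, with induced metric $g_n$, and let $q_n:S_n\to\Sigma$ be induced by $x^{-1}r_C$. The normal rays of $C$ identify the exterior of $C/\Gamma$ with $S_n\times\mathbb R$ and retract it to $\partial C/\Gamma$. So $q_n$ is an orientation-preserving homotopy equivalence.

The map $q_n$ is 1-Lipschitz. For the opposite estimate, suppose that $y_n\in\partial C_n$ converge together with their normals. Because $C\subset C_n$, the limit normal determines the point $\lim r_C(y_n)$, on the correct side when $C$ is two-dimensional. Lemma 2.1 and the compactness of $\Sigma$ now show that the distortion of $q_n$ tends to zero. So $(S_n,g_n,q_n)$ is an approximation of $d$.

Take $\psi_n$ from Lemma 7.1. Since $q_n\psi_n\to\mathrm{id}$, the $\psi_n$ lift to equivariant orientation-preserving diffeomorphisms $x_n:\widetilde\Sigma\to\partial C_n$ with $r_Cx_n\to x$. Hence $x_n\to x$.

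By Proposition 5.1, $(\rho,C_n,x_n)=\mathcal R(\psi_n^*g_n)$. By Lemma 7.2 these converge to $\mathcal R(d)$. Therefore $(\rho,C,x)=\mathcal R(d)$.

**Continuity.** Let $d_n\to d$ uniformly. Choose a metric $g_n$ with $K>-1$, smooth for the smooth structure of $d_n$, whose distance is within $1/n$ of $d_n$ and whose realization $(\rho_n,x_n)$ is within $1/n$ of $\mathcal R(d_n)$.

Then $(\Sigma,g_n,\mathrm{id})$ is an approximation of $d$. Along a subsequence, Lemmas 7.1 and 7.2 give $\psi_n\to\mathrm{id}$ with $(\rho_n,x_n\widetilde\psi_n)\to\mathcal R(d)$, where $\widetilde\psi_n$ is the lift close to the identity. Hence $\mathcal R(d_n)\to\mathcal R(d)$ along this subsequence. The argument applies to every subsequence, so the whole sequence converges. ∎

### Proof of Theorem A

Write $M_i=C_i/\Gamma_i$, and lift $F$ to $\widetilde F:C_0\to C_1$. We claim that $\widetilde F|_{\partial C_0}$ is the restriction of an isometry $J$ of $\mathbb H^3$ with $JC_0=C_1$.

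Suppose first that $\Gamma_0$ is elementary. The ideal boundaries of the $C_i$ are their limit sets, so they have at most two points. The claim is then Pogorelov's theorem [Po] when $C_0$ is compact. Otherwise it is the theorem of [LLR]: an isometry between the boundaries of non-compact closed convex sets whose ideal boundaries have zero length extends to $\mathbb H^3$.

If $\Gamma_0$ is non-elementary, pass to the orientation-preserving subgroups, and reflect $C_1$ if necessary. The metric $d$ of $\partial M_0$ is an Alexandrov metric, being a limit of the smooth metrics constructed in the uniqueness proof. The identity of $\partial C_0$ and the map $\widetilde F|_{\partial C_0}$ give two realizations of $d$. Theorem B provides $J$.

An isometry that preserves $C_0$ and fixes $\partial C_0$ pointwise is the identity. So $J$ is equivariant for the full groups, with the same isomorphism as $\widetilde F$. The geodesic homotopy from $\widetilde F$ to $J$ stays in $C_1$, is equivariant, and is constant on the boundary. It descends to the required homotopy. ∎
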